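# Calderón–Zygmund theory for degenerate fully nonlinear elliptic equations

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the Caffarelli–Escauriaza $W^{2,p}$ theorem for the degenerate equation $|Du|^\gamma F(D^2u,x)=f$. If $F$ is convex and $f\in L^p$ with $n-\varepsilon<p<\infty$, then $|Du|^\gamma Du\in W^{1,p}_{\rm loc}$. Here $\varepsilon>0$ does not depend on $\gamma$. Without convexity we prove a pointwise potential estimate for the gradient. It gives $C^1$ regularity for $f\in L^{n,1}$, and sharp estimates for $n-\varepsilon<p\le n$. We also prove the ABP and Harnack inequalities with $L^{n-\varepsilon}$ data for equations that hold only where the gradient is large.

## 1. Introduction

Let $n\ge2$, $\gamma>0$, $m=1+\gamma$ and $V(\xi)=|\xi|^\gamma\xi$. We study
$$|Du|^\gamma F(D^2u,x)=f\quad\text{in }B_1\subset\mathbb R^n.\tag{1.1}$$
The operator $F$ is continuous, $F(0,x)=0$, and
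$$\mathcal M^-(Y)\le F(X+Y,x)-F(X,x)\le\mathcal M^+(Y),$$
where $\mathcal M^\pm$ are the Pucci operators with constants $\lambda,\Lambda$. Write $\langle g\rangle_B$ for the mean of $g$ over $B$. Following Caffarelli, set
$$\beta(x,y)=\sup_{X\neq0}\frac{|F(X,x)-F(X,y)|}{|X|},\qquad \omega_F=\sup_{B_r(y)\subset B_1}\langle\beta(\cdot,y)^n\rangle_{B_r(y)}^{1/n}.$$

### Previous results

For $\gamma=0$ and convex $F$, Caffarelli [C] proved $W^{2,p}$ estimates for $p>n$, and Escauriaza [E] extended them to $p>n-\varepsilon$. Gradient potential estimates for $\gamma=0$ are due to Daskalopoulos, Kuusi and Mingione [DKM]. For $\gamma>0$ the best results were the following.

* For bounded $f$, solutions are $C^{1,\alpha}$ (Imbert–Silvestre [IS1]). The sharp exponent was found in [ART].
* For $f\in L^p$ with $p>n$, the sharp $C^{1,\alpha}$ estimate is due to Kim and Lee [KL], and independently to Pimentel, Santos and Teixeira. See [WYZ], which extends it to measurable data and general degeneracies.
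* For $f\in L^{n,1}$, Kim and Lee proved that $u$ is log-Lipschitz. They asked whether a Hölder estimate holds for some $p<n$.
* For $f\in L^n$, Byun, Kim and Oh [BKO] bounded $|Du|^\gamma D^2u$ in $L^\delta$ for some small $\delta>0$.
* For equations that hold only where the gradient is large, the ABP and Harnack inequalities were known with $L^n$ data [I, IS2, Mo].

### New results

Throughout, $q=q(n,\lambda,\Lambda)\in(n/2,n)$ is the exponent of Proposition 2.1. A *solution* of (1.1) is a locally uniform limit of viscosity solutions with continuous right-hand sides $f_j\to f$ in $L^q_{\rm loc}$. This includes every viscosity solution with continuous $f$.

**Theorem 1.** *Let $q<p<\infty$. There are $\omega_0,C>0$, depending only on $n,\lambda,\Lambda,\gamma,p$, with the following property. Suppose that $F(\cdot,x)$ is convex or concave for each $x$, and that $\omega_F\le\omega_0$. Then every solution of (1.1) with $f\in L^p(B_1)$ satisfies*
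$$\big\||Du|^\gamma Du\big\|_{W^{1,p}(B_{1/2})}\le C\big(\|u\|_{L^1(B_1)}^{1+\gamma}+\|f\|_{L^p(B_1)}\big).\tag{1.2}$$

No smaller power of $|Du|$ works for all $p$, as $u=|x_1|^{1+1/m}$ shows. For $p>n$, Morrey's embedding recovers the sharp exponent $(1-n/p)/m$ of [KL] for convex $F$.

The next theorem needs no convexity.

**Theorem 2.** *There are $\omega_0,C>0$, depending only on $n,\lambda,\Lambda,\gamma$, such that if $\omega_F\le\omega_0$, every solution of (1.1) is in $W^{1,1}_{\rm loc}$ and*
$$|Du(x)|^{m}\le C\langle|Du|\rangle_{B_r(x)}^{m}+C\int_0^r\langle|f|^q\rangle_{B_t(x)}^{1/q}\,dt$$
*whenever $B_r(x)\Subset B_1$ and $x$ is a Lebesgue point of $Du$. Moreover:*

*(a) If $f\in L^{n,1}$, then $u\in C^1(B_1)$.*

*(b) If $f\in L^n$, then $u$ has the local modulus of continuity $t\,|\log t|^{\frac{n-1}{nm}}$.*

*(c) If $f\in L^p$ with $q<p<n$, then $Du\in L_{\rm loc}^{mnp/(n-p)}$ and $u\in C_{\rm loc}^{1-\frac{n-p}{mp}}$.*

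*In each case the corresponding norm on $B_{1/2}$ is bounded by a constant times $\|u\|_{L^1(B_1)}+\|f\|^{1/m}$.*

Part (a) improves the log-Lipschitz theorem of [KL] to $C^1$, and (c) answers their question with the optimal exponent. All three parts are sharp for $F=\operatorname{tr}$. For (c), take $u=|x|^\theta$. For (a) and (b), take $u=x_1\log^\theta(2/|x|)$, for which $|f|\le C|x|^{-1}\log^{\theta m-1}(2/|x|)$. This example shows that the exponent in (b) cannot be lowered, and that $L^{n,1}$ cannot be replaced by any $L^{n,s}$ with $s>1$.

We say that an inequality holds *where $|Du-\xi|>T$* if it holds in the viscosity sense for all test functions whose gradient at the contact point satisfies this condition.

**Theorem 3.** *Let $u,g\in C(\overline B_1)$, with $g\ge0$, and let $T\ge0$. Suppose that $\mathcal M^+(D^2u)\ge-g$ and $\mathcal M^-(D^2u)\le g$ where $|Du|>T$. Put $A=T+\|g\|_{L^q(B_1)}$. Then*
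$$\sup_{B_1}u\le\sup_{\partial B_1}u+CA,\qquad\|u\|_{C^\alpha(B_{1/2})}\le C(\|u\|_{L^1(B_1)}+A).$$
*If $u\ge0$, then also $\sup_{B_{1/2}}u\le C(\inf_{B_{1/2}}u+A)$. Here $C$ and $\alpha>0$ depend only on $n,\lambda,\Lambda$.*

The method also applies to the $(\gamma+2)$-Laplacian.

**Theorem 4.** *Let $0<\alpha\le1/m$ be such that all weak solutions of $\operatorname{div}V(Dh)=0$ satisfy*
$$\|h\|_{C^{1,\alpha}(B_{1/2})}\le C\|h\|_{L^\infty(B_1)}.\tag{1.3}$$
*Let $1<p<\infty$ and $(p-2)(1-m\alpha)<\gamma\alpha$. Then (1.2) holds for weak solutions $u\in W^{1,\gamma+2}_{\rm loc}(B_1)$ of $\operatorname{div}V(Du)=f$.*

*Consequently, (1.2) holds for this equation for all $1<p<\infty$ if and only if (1.3) holds for all $\alpha<1/m$.*

The last condition is a weak form of the $C^{p'}$ conjecture. It is known in the plane [ATU], and in every dimension for small $\gamma$ [LL] and for large $\gamma$ [MWZ]. In these cases we obtain the full range $1<p<\infty$.

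For this equation, the case $p=2$ is due to Cianchi and Maz'ya [CM], and fractional estimates in the plane are in [BDW]. De Filippis, Kuusi and Mingione [DFKM] have very recently proved Calderón–Zygmund estimates for the flux. We claim no priority for exponents covered there; the point of Theorem 4 is large $p$.

### Method

The correctors of [KL] must have small gradient, so that they do not push a test function into the degenerate set. Such correctors do not exist for $L^p$ data with $p<n$. We construct instead correctors that are *monotone in one direction*. Monotonicity is a convex constraint, so the duality argument of Fabes and Stroock [FS] can be adapted. We do not know whether the resulting $q$ can be taken equal to Escauriaza's exponent.

For Theorem 1, we stop at the scales where the second differences of $u$ become large, and glue the approximating quadratic polynomials at those scales. The glued function solves a *uniformly* elliptic equation with controlled right-hand side, so Caffarelli's theorem applies to it.

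### Results used

We use Krylov–Safonov theory, the local maximum principle, the Evans–Krylov theorem, and the standard existence, uniqueness and stability results for $F(D^2h)=0$; see [CC]. We also use the following two theorems.

* [IS2, Theorem 1.1]. A continuous function satisfying the two inequalities of Theorem 3 with locally bounded $g$ is in $C^{\alpha_0}_{\rm loc}$, where $\alpha_0=\alpha_0(n,\lambda,\Lambda)>0$.
* [CC, Theorem 7.1], combined with the local maximum principle. Let $n<P<\infty$, let each $F(\cdot,x)$ be convex or concave, and let $\omega_F$ be small depending on $n,\lambda,\Lambda,P$. Then every smooth $w$ satisfies
$$\|D^2w\|_{L^P(B_{1/4})}\le C\big(\|w\|_{L^1(B_{1/2})}+\|F(D^2w,\cdot)\|_{L^P(B_{1/2})}\big).\tag{1.4}$$

## 2. Monotone correctors

**Proposition 2.1.** *There are $q\in(n/2,n)$ and $C$, depending only on $n,\lambda,\Lambda$, such that for every $0\le g\in C(\overline B_1)$ and every unit vector $\nu$ there is $w\in C^2(\mathbb R^n)$ with*
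$$\mathcal M^+(D^2w)\le-g,\qquad\partial_\nu w\ge0,\qquad|w|\le C\|g\|_{L^q(B_1)}\qquad\text{in }\overline B_1 .$$

*Proof.* We may assume $\nu=e_1$ and $g\not\equiv0$. Write $K=\overline B_1$ and $n'=n/(n-1)$.

*Step 1: duality.* On $C(K)^3$ define
$$\mathcal N(g_1,g_2,g_3)=\inf\big\{\|w-g_3\|_{C(K)}:\ w\in C^2(\mathbb R^n),\ -\mathcal M^+(D^2w)\ge g_1,\ \partial_1w\ge g_2\text{ on }K\big\}.$$
Using multiples of $w_0=3x_1-|x|^2$, we see that $\mathcal N\le C\sum\|g_i\|_{C(K)}$. Since $\mathcal M^+$ is sublinear, so is $\mathcal N$. By the Hahn–Banach and Riesz theorems, there are measures $G,\mu,\sigma$ on $K$ with
$$\int g_1\,dG+\int g_2\,d\mu+\int g_3\,d\sigma\le\mathcal N(g_1,g_2,g_3),\qquad\int g\,dG=\mathcal N(g,0,0).$$
The competitor $w=0$ shows that $G,\mu\ge0$ and $|\sigma|(K)\le1$. Since $\mathcal N(-\mathcal M^+(D^2w),\partial_1w,w)=0$, we have
$$\int-\mathcal M^+(D^2w)\,dG+\int\partial_1w\,d\mu\le\int|w|\,d|\sigma|\qquad\text{for all }w\in C^2(\mathbb R^n).\tag{2.1}$$
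Taking $w=w_0$ gives $G(K)+\mu(K)\le C$. Extend the three measures by zero to $\mathbb R^n$. It suffices to bound $G$ in a Lebesgue space with a universal exponent larger than $n'$.

*Step 2: $\mu$ does not concentrate.* For $y\in B_2$ and $0<r\le1$ put
$$\rho=(|x-y|^2+r^2)^{1/2},\qquad w=\rho^{-\varepsilon}\big(2(x_1-y_1)-\rho\big).$$
We have $|D\rho|\le1$, $0\le D^2\rho\le\rho^{-1}I$ and $\Delta\rho\ge(n-1)/\rho$. Hence
$$\partial_1w\ge(1-3\varepsilon)\rho^{-\varepsilon},\qquad D^2w=-\rho^{-\varepsilon}D^2\rho+O(\varepsilon\rho^{-1-\varepsilon}).$$
Fix a small universal $\varepsilon<1/6$ so that $\mathcal M^+(D^2w)\le0$. Since $|w|\le C$ on $K$, (2.1) gives $\mu(B_r(y))\le Cr^\varepsilon$. For all other balls this bound is trivial.

Define
$$H(x)=\sup_{r>0}\big(r^{1-n}\mu(B_r(x))+r^{2-n}|\sigma|(B_r(x))\big),$$
and let $M$ be the Hardy–Littlewood maximal operator. The first term is at most $C\min(rM\mu,r^{1-n+\varepsilon})$, and the second is at most $C\min(r^2M|\sigma|,r^{2-n})$. Therefore
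$$H\le C(M\mu)^{1-\frac1{n-\varepsilon}}+C(M|\sigma|)^{1-\frac2n}.$$
Both exponents are smaller than $1/n'$. The weak $(1,1)$ inequality gives $\|H\|_{L^s(B_8)}\le C$ for a universal $s>n'$.

*Step 3: a reverse Hölder inequality.* We use Monge–Ampère barriers, an idea that goes back to Alexandrov and Krylov. Let $0\le\phi\in C_c^\infty(B_1)$ with $\langle\phi^n\rangle_{B_1}=1$. Let $z$ be the smooth convex solution of $\det D^2z=\phi^n+1$ in $B_3$ with zero boundary values [CNS].

Alexandrov's estimate gives $|z|\le C$, and then convexity gives $|Dz|\le C$ in $B_2$. The arithmetic–geometric mean inequality gives $\Delta z\ge n\phi$. Take a cutoff $0\le\zeta\in C_c^\infty(B_2)$ equal to $1$ on $B_1$, and put $w=-\zeta z$. Then
$$-\mathcal M^+(D^2w)\ge n\lambda\phi-C1_{B_2},\qquad|w|+|Dw|\le C1_{B_2}.$$
For any ball $B=B_r(y)$, insert $r^2w((x-y)/r)$ in (2.1):
$$\int\phi\Big(\frac{x-y}r\Big)\,dG\le C\big(G(2B)+r\mu(2B)+r^2|\sigma|(2B)\big).$$
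By duality, $G$ has a density with $\|G\|_{L^{n'}}\le C$, and
$$\langle G^{n'}\rangle_B^{1/n'}\le C\langle G\rangle_{2B}+C\inf_BH\qquad\text{for every ball }B.$$
Since $H\in L^s$ with $s>n'$, Gehring's lemma in its inhomogeneous form [G, Ch. V] gives $\|G\|_{L^{q'}(B_1)}\le C$ for a universal $q'>n'$. Decreasing $q'$, we may assume that its conjugate exponent $q$ exceeds $n/2$. Thus $\mathcal N(g,0,0)=\int gG\le C\|g\|_{L^q}$. ∎

## 3. Stability and compactness

**Lemma 3.1.** *Let $v_j$ be continuous and locally uniformly bounded in an open set, with upper half-relaxed limit $v$. Let $F_j(X,x)$ and $F_\infty(X)$ be operators as in Section 1, with $F_j(X,\cdot)\to F_\infty(X)$ in $L^q_{\rm loc}$ for each $X$. Let $\xi_j\to\xi\in\mathbb R^n\cup\{\infty\}$. Suppose that for each $\varepsilon>0$ there are continuous $g_j\ge0$, tending to $0$ in $L^q_{\rm loc}$, such that for large $j$*
$$F_j(D^2v_j,x)\ge-g_j\quad\text{where }|Dv_j-\xi_j|>\varepsilon(1+|\xi_j|).$$
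*Then $F_\infty(D^2v)\ge0$ in the usual viscosity sense. The symmetric statement holds for supersolutions.*

*Proof.* Suppose that a quadratic polynomial $\varphi$ with Hessian $X$ touches $v$ from above at $0$, and that $F_\infty(X)<0$. We may assume that the contact is strict.

First let $D\varphi(0)\ne\xi$, and let $\nu_j$ be the direction of $D\varphi(0)-\xi_j$. There are $\varepsilon>0$ and a small closed ball $B$ about $0$ such that, for large $j$,
$$\nu_j\cdot(D\varphi-\xi_j)>\varepsilon(1+|\xi_j|)\quad\text{on }B.$$
Let $w_j$ be the corrector of Proposition 2.1, rescaled to $B$, for the direction $\nu_j$ and the function $g_j+|F_j(X,\cdot)-F_\infty(X)|$. Then $w_j\to0$ uniformly on $B$. Along a subsequence, $v_j-\varphi-w_j$ therefore has an interior maximum in $B$. Since $\partial_{\nu_j}w_j\ge0$, the test function $\varphi+w_j$ is admissible there. But
$$F_j(X+D^2w_j,x)\le F_j(X,x)+\mathcal M^+(D^2w_j)\le F_\infty(X)-g_j<-g_j,$$
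a contradiction.

Now let $D\varphi(0)=\xi$. We use a variant of the cutting argument of [IS1]. Since $F_\infty(X)<0$, the matrix $X$ has a unit eigenvector $\nu$ with a negative eigenvalue. For small $t>0$, the function $v-\varphi+t|\nu\cdot x|$ has a local maximum at a point $x_t$ near $0$. Changing the sign of $\nu$, assume $\nu\cdot x_t\ge0$. With $\psi=\varphi-t\,\nu\cdot x$, the function $v-\psi$ also has a local maximum at $x_t$, and
$$\nu\cdot(D\psi(x_t)-\xi)=\nu\cdot Xx_t-t<0.$$
This is excluded by the first case. ∎

**Lemma 3.2.** *Let $\gamma\ge0$ and $\xi\in\mathbb R^n$. Let $v,g\in C(B_1)$ satisfy $\langle|v|\rangle_{B_1}\le1$, $g\ge0$ and $\|g\|_{L^q(B_1)}\le1$. Suppose that, where $|Dv-\xi|>1$,*
$$|Dv-\xi|^\gamma\mathcal M^+(D^2v)\ge-(1+|\xi|)^\gamma g,\qquad|Dv-\xi|^\gamma\mathcal M^-(D^2v)\le(1+|\xi|)^\gamma g.$$
*Then $\|v\|_{C^\alpha(B_{3/4})}\le C$, with $\alpha=\alpha(n,\lambda,\Lambda)>0$ and $C=C(n,\lambda,\Lambda,\gamma)$.*

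*Proof.* We use a blow-up argument in the style of L. Simon. Fix $\alpha\in(0,1)$ smaller than $\alpha_0$, than $2-n/q$, and than the Krylov–Safonov exponent. Put $\delta_x=7/8-|x|$ and
$$L=\sup_{x\ne y\in B_{7/8}}\min(\delta_x,\delta_y)^{n+\alpha}\frac{|v(x)-v(y)|}{|x-y|^\alpha}.$$
This is finite by [IS2]. Averaging over $B_{\kappa\delta_x}(x)$ gives
$$\delta_x^n|v(x)|\le C\kappa^\alpha L+C\kappa^{-n}\qquad(0<\kappa\le1/2).\tag{3.1}$$
So it suffices to bound $L$.

Suppose that $L_j\to\infty$ for a sequence $(v_j,g_j,\xi_j)$. Choose $x_j,y_j$ realizing at least half of $L_j$. Set $r_j=|x_j-y_j|$, $\delta_j=\min(\delta_{x_j},\delta_{y_j})$ and $A_j=L_j\delta_j^{-n-\alpha}\to\infty$. By (3.1), $\sup_x\delta_x^n|v_j(x)|=o(L_j)$, so $r_j/\delta_j\to0$. The functions
$$\tilde v_j(z)=\frac{v_j(x_j+r_jz)-v_j(x_j)}{A_jr_j^\alpha}$$
vanish at $0$ and have $C^\alpha$ seminorm at most $2^{n+\alpha}$ on $B_{\delta_j/(2r_j)}$. Also $|\tilde v_j|\ge1/2$ at some point of $\partial B_1$. A subsequence converges locally uniformly to a nonconstant function $\tilde v$ on $\mathbb R^n$ with $|\tilde v(z)|\le C|z|^\alpha$.

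Let $t_j=r_j^{1-\alpha}/A_j\to0$ and $\tilde\xi_j=t_j\xi_j$. We may assume that $\tilde\xi_j$ converges in $\mathbb R^n\cup\{\infty\}$. If $t_j<\varepsilon<1$, then where $|D\tilde v_j-\tilde\xi_j|>\varepsilon(1+|\tilde\xi_j|)$ we have
$$\mathcal M^+(D^2\tilde v_j)\ge-\tilde g_j,\qquad\mathcal M^-(D^2\tilde v_j)\le\tilde g_j,\qquad\tilde g_j(z)=\varepsilon^{-\gamma}A_j^{-1}r_j^{2-\alpha}g_j(x_j+r_jz).$$
Moreover $\|\tilde g_j\|_{L^q}\le\varepsilon^{-\gamma}A_j^{-1}r_j^{2-\alpha-n/q}\to0$. By Lemma 3.1, $\mathcal M^-(D^2\tilde v)\le0\le\mathcal M^+(D^2\tilde v)$ in $\mathbb R^n$. The Krylov–Safonov estimate on large balls forces $\tilde v$ to be constant, a contradiction. ∎

**Proof of Theorem 3.** Let $w$ be the corrector for $g+\varepsilon$ in the direction $e_1$. Then $u-w-(T+\varepsilon)x_1$ has no interior maximum. Letting $\varepsilon\to0$ gives the first estimate. The second follows from Lemma 3.2 with $\gamma=0$ and $\xi=0$, after dividing $u$ by a constant.

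For the Harnack inequality, we first claim that there are $k,\varepsilon>0$ with the following property:

> If $v\ge0$ in $B_3$, $v\ge1$ in $B_1$, $\mathcal M^-(D^2v)\le g$ where $|Dv|>T$, and $T+\|g\|_{L^q(B_3)}\le\varepsilon$, then $v\ge2^{-k}$ in $B_2$.

Otherwise, take counterexamples $v_j$ with $\varepsilon\to0$ and $k\to\infty$. The functions $\min(v_j,1)$ satisfy the same inequalities. By Lemma 3.1, their lower half-relaxed limit is a nonnegative supersolution of $\mathcal M^-=0$. It equals $1$ in $B_1$ and vanishes somewhere in $\overline B_2$, contradicting the strong maximum principle.

By scaling and a chain of balls, it suffices to bound $\sup_{B_1}u$ when $u\ge0$ satisfies the inequalities in $B_{12}$ and $\inf_{B_1}u+T+\|g\|_{L^q(B_{12})}\le1$. Let $L=\max_{\overline B_2}(2-|x|)^ku$ be attained at $x_0$, and suppose that $L$ is large. With $\rho=1-|x_0|/2$, we have $u\le2^ku(x_0)$ in $B_\rho(x_0)$. The Hölder estimate gives $u\ge u(x_0)/2$ in $B_{c\rho}(x_0)$.

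Now apply the claim repeatedly. Its smallness condition holds after rescaling because $q>n/2$ and $L$ is large. We get $u\ge c'Lr^{-k}$ in $B_r(x_0)$ for $r=2^ic\rho$, up to a radius in $[3,6)$. That ball contains $B_1$, so $L\le C$. ∎

## 4. Approximation and potential estimates

For a ball $B=B_r(x)\Subset B_1$, let $\ell_B$ be the $L^2(B)$-projection of $u$ onto the affine functions. Define
$$b(B)=D\ell_B,\qquad e(B)=r^{-1}\langle|u-\ell_B|\rangle_B,\qquad s(B)=|b(B)|+e(B),$$
$$E(B)=s(B)^\gamma e(B),\qquad d(B)=r\langle|f|^q\rangle_B^{1/q}.$$
We also write $b(x,r)$, $e(x,r)$, and so on. We write $b_h,e_h$ for the same quantities computed for another function $h$. The excess $E$ measures the oscillation of $V(Du)$; working with this field follows Kuusi and Mingione [KM].

Note that $b(\cdot,r)=D(u*\varphi_r)$, where $\varphi=c(1-|x|^2)_+$ has integral one. For every affine $\ell$,
$$e(B)+|b(B)-D\ell|\le Cr^{-1}\langle|u-\ell|\rangle_B.\tag{4.1}$$
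Consequently, if $B'\subset B$ has radius at least $\kappa r$, then
$$\begin{gathered}e(B')+|b(B')-b(B)|\le C_\kappa e(B),\qquad s(B')\le C_\kappa s(B),\\ E(B')+|V(b(B'))-V(b(B))|\le C_\kappa E(B).\end{gathered}\tag{4.2}$$

The rescaling $u\mapsto u(y+r\,\cdot)/(ar)$ replaces $F$ by $\frac raF(\frac arX,y+rx)$ and $f$ by $ra^{-m}f(y+r\,\cdot)$. It preserves ellipticity and convexity, and does not increase $\omega_F$. It divides $b,e,s$ by $a$, and divides $E,d$ by $a^m$.

**Proposition 4.1.** *For each $\eta\in(0,1)$ there is $\delta_\eta>0$ with the following property. Let $u$ solve (1.1) with $\omega_F\le\delta_\eta$. Let $B=B_r(y)\Subset B_1$ and $a>0$ satisfy*
$$e(B)\le a,\qquad d(B)\le\delta_\eta(|b(B)|+a)^\gamma a.$$
*Then there is a solution $h$ of $F(D^2h,y)=0$ in $\frac12B$ with $\langle|u-h|\rangle_{\frac12B}\le\eta ar$.*

*Proof.* It suffices to treat viscosity solutions with continuous $f$. For a limit of such solutions, apply that case to a close approximant, with $2a$ and $\eta/3$. By scaling, take $B=B_1$ and $a=1$.

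Suppose that $(u_j,f_j,F_j)$ are counterexamples with $\delta_\eta=1/j$. Let $\ell_j$ be the affine projection of $u_j$, and put
$$v_j=u_j-\ell_j,\qquad\xi_j=-D\ell_j,\qquad g_j=(1+|\xi_j|)^{-\gamma}|f_j|.$$
Then $g_j\to0$ in $L^q$. By Lemma 3.2, a subsequence of $v_j$ converges uniformly in $B_{3/4}$ to some $v$. We may also assume that $\xi_j$ converges in $\mathbb R^n\cup\{\infty\}$ and that $F_j(\cdot,0)\to F_\infty$ locally uniformly. Since $\omega_{F_j}\to0$, we have $F_j(X,\cdot)\to F_\infty(X)$ in $L^n$. Lemma 3.1, applied with the functions $\varepsilon^{-\gamma}g_j$, gives $F_\infty(D^2v)=0$.

Let $h_j$ solve $F_j(D^2h_j,0)=0$ in $B_{1/2}$ with boundary values $v$. By equicontinuity, stability and uniqueness, $h_j\to v$ uniformly. Thus $h=h_j+\ell_j$ satisfies the conclusion for large $j$, a contradiction. ∎

We record the properties of this $h$. If $B'\subset\frac12B$ has radius $\kappa r$, then (4.1), applied to $u-h$, gives
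$$|e(B')-e_h(B')|+|b(B')-b_h(B')|\le C\eta\kappa^{-n-1}a.\tag{4.3}$$
The function $h-\ell_B$ solves the same equation as $h$, and $\langle|h-\ell_B|\rangle_{\frac12B}\le Car$. Hence, for a universal $\alpha\in(0,1)$,
$$|Dh-b(B)|+r^\alpha[Dh]_{C^\alpha}\le Ca\quad\text{in }\tfrac14B.\tag{4.4}$$
If $F(\cdot,y)$ is convex or concave, the Evans–Krylov theorem also gives
$$r|D^2h|+r^{1+\alpha}[D^2h]_{C^\alpha}\le Ca\quad\text{in }\tfrac14B.\tag{4.5}$$

**Lemma 4.2.** *If $\omega_F$ is small, there is $\tau\in(0,1/4)$ such that, for $B=B_r(x)\Subset B_1$ and $0<\rho\le r$,*
$$E(\tau B)\le\tfrac12E(B)+Cd(B),\tag{4.6}$$
$$E(x,\rho)+|V(b(x,\rho))-V(b(x,r))|\le CE(x,r)+C\int_\rho^rd(x,t)\,\frac{dt}t.\tag{4.7}$$

*Proof.* We may assume $e(B)>0$. Take $\eta=\tau^{n+2}$. If $d(B)\le\delta_\eta E(B)$, apply Proposition 4.1 with $a=e(B)$. By (4.3) and (4.4), $e(\tau B)\le C\tau^\alpha e(B)$ and $s(\tau B)\le Cs(B)$, with $C$ independent of $\tau$. So $E(\tau B)\le\frac12E(B)$ for a small fixed $\tau$. If instead $d(B)>\delta_\eta E(B)$, then (4.2) gives $E(\tau B)\le Cd(B)$. This proves (4.6).

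Let $r_j=\tau^jr/2$. Summing (4.6) gives
$$\sum_{j\le k}E(x,r_j)\le2E(x,r_0)+C\sum_{j<k}d(x,r_j).$$
Since $d(x,r_j)\le C\int_{r_j}^{2r_j}d(x,t)\,dt/t$, estimate (4.7) follows by telescoping with (4.2). ∎

**Proof of Theorem 2.** Extend $f$ by zero, and put $W(x,r)=\int_0^rd(x,t)\,dt/t$. Since $s^m\le C(|b|^m+E)$ and $E\le s^m$, (4.7) gives
$$s(x,\rho)^m\le Cs(x,r)^m+C\int_\rho^rd(x,t)\,\frac{dt}t.\tag{4.8}$$
By Minkowski's inequality, $W(\cdot,r)$ is locally in $L^q$. So the gradients $D(u*\varphi_\rho)$ are locally bounded in $L^{mq}$, and $u\in W^{1,mq}_{\rm loc}$. At Lebesgue points, $b(x,\rho)\to Du(x)$. The potential estimate follows from (4.8) and Poincaré's inequality.

Let $d^*(t)=t\big[(|f|^q)^{**}(|B_t|)\big]^{1/q}$, where $g^{**}$ is the running mean of the decreasing rearrangement of $g$. Then $d(x,t)\le d^*(t)$. Since $q<n$, Hardy's inequality for decreasing functions gives
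$$\|d^*\|_{L^1(dt/t)}\le C\|f\|_{L^{n,1}},\qquad\|d^*\|_{L^n(dt/t)}\le C\|f\|_{L^n}.$$

(a) Both $d(x,r)$ and $W(x,r)$ tend to $0$ uniformly as $r\to0$. By (4.6), $E(x,r)\to0$ locally uniformly. By (4.7), the continuous functions $V(b(\cdot,\rho))$ converge locally uniformly as $\rho\to0$. Hence $Du$ is continuous, and (4.8) bounds it.

(b) By (4.8) and Hölder's inequality,
$$s(x,\rho)^m\le C\big(\|u\|_{L^1}^m+\|f\|_{L^n}\big)|\log\rho|^{1-1/n}\qquad(x\in B_{3/4},\ \rho\le1/8).$$
The mean oscillation of $u$ on $B_\rho(x)$ is at most $\rho\,s(x,\rho)$. Summing over dyadic radii gives the modulus of continuity.

(c) Let $M_qf=(M|f|^q)^{1/q}$, with $M$ the uncentered maximal operator. We have $d(x,t)\le\min(tM_qf(x),Ct^{1-n/p}\|f\|_{L^p})$. As in Hedberg's argument, integration gives $W\le C(M_qf)^{1-p/n}\|f\|_{L^p}^{p/n}$. Since $p>q$, it follows that $\|W\|_{L^{np/(n-p)}}\le C\|f\|_{L^p}$. Now use (4.8) and Morrey's embedding. ∎

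## 5. Proof of Theorem 1

For a cube $Q$ with center $x_Q$, let $B_Q$ be the concentric ball of radius $r_Q=100\operatorname{diam}Q$. Write $e(Q)=e(B_Q)$, and so on. Fix a cube $Q_0$ of dimensional size with $B_{Q_0}\Subset B_1$. By a covering argument, it suffices to prove the estimate on $Q_0$.

From now on, all cubes are dyadic subcubes of $Q_0$. If $Q'\subset Q$, then $B_{Q'}\subset B_Q$. Set
$$\Gamma(Q)=\frac{e(Q)^m}{r_Q},\qquad\Theta(Q)=\frac{E(Q)}{r_Q},\qquad\Theta^*_Q(x)=\sup_{x\in Q'\subset Q}\Theta(Q').$$
Define $\Gamma_Q^*$ in the same way, and omit the subscript when $Q=Q_0$. Our aim is to bound $\Theta^*$ in $L^p$. The smaller quantity $\Gamma^*$, which controls the degenerate scales, has a pointwise bound.

**Lemma 5.1.** *If $\omega_F$ is small, then $\Gamma^*\le C(\Gamma(Q_0)+M_qf)$ in $Q_0$.*

*Proof.* Let $x\in Q'\subset Q$ with $r_{Q'}=\tau r_Q$, where $\tau$ is a small power of $1/2$. Put
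$$\eta=\tau^{n+2},\qquad t=\max\big(\Gamma(Q),M_qf(x)/\delta_\eta\big),\qquad a=(tr_Q)^{1/m}.$$
We may assume $0<t<\infty$. Proposition 4.1 applies in $B_Q$, and (4.3) and (4.5) give $e(Q')\le C\tau a$. Since $m>1$, we can fix $\tau$ so that $C\tau\le\tau^{1/m}$. Then $\Gamma(Q')\le t$. Iterate, and use (4.2) for the intermediate generations. ∎

The next lemma is the main step.

**Lemma 5.2.** *Let $P>n$. There is $C_0$ such that for each large $N$ there is $\delta>0$ with the following property. If $\omega_F\le\delta$, $t>0$ and $\Theta(Q_1)\le t$, then*
$$\big|\{x\in Q_1:\ \Theta_{Q_1}^*(x)>2^\gamma Nt,\ \ \Gamma^*(x)+M_qf(x)\le\delta t\}\big|\le C_0N^{-P}|Q_1|.$$

*Proof.* Multiplying $u$ by a constant, assume $t=1$. Let $\mathcal G=\{x\in Q_1:\Gamma^*+M_qf\le\delta\}$. Given $N$, we will choose $K$ large, then $\kappa$ small, then $\eta$ small, and finally $\delta$ small. Constants $C$ do not depend on any of these five parameters.

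*Step 1: reduction to a cube with large slope.* Consider the maximal cubes $R\subset Q_1$ with $s(R)^m\ge Kr_R$. If a cube $Q$ meets $\mathcal G$ and $s(Q)^m\le CKr_Q$, then for small $\delta$
$$\Theta(Q)=\big(s(Q)^m/r_Q\big)^{\gamma/m}\,\Gamma(Q)^{1/m}\le(CK)^{\gamma/m}\delta^{1/m}\le1 .$$
Among the subcubes of $Q_1$ that meet $\mathcal G$, this applies to those not contained in any $R$. By (4.2) and maximality, it also applies to each $R\ne Q_1$. So it suffices to prove the estimate with $Q_1$ replaced by a cube $R$ such that $\Theta(R)\le1$ and $s(R)^m\ge Kr_R$.

Rescale $B_R$ to $B_1$ with $a=r_R/s(R)^\gamma$. In the new variables,
$$e(R)\le1,\qquad S:=s(R)\ge K,$$
and both $\Theta$ and $f$ have been multiplied by $S^\gamma$. Thus $M_qf\le\delta S^\gamma$ on $\mathcal G$, and we must show
$$|\{x\in\mathcal G\cap R:\Theta_R^*>2^\gamma NS^\gamma\}|\le CN^{-P}.$$

*Step 2: stopping cubes.* Let $b_0=b(R)$. Call the maximal cubes $Q\subset R$ with $e(Q)>Nr_Q$ *stopping cubes*. By (4.2), they satisfy $r_Q\le1/100$ when $N$ is large, so $B_Q\subset B_{1/4}$. If $Q\subset R$ is not strictly contained in a stopping cube, then (4.2) and telescoping give
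$$e(Q)\le CNr_Q,\qquad|b(Q)-b_0|\le CN.\tag{5.1}$$
Take $K\gg N$. If $x\in R$ lies in no stopping cube, then $\Theta^*_R(x)\le(2S)^\gamma N$. It therefore suffices to prove
$$\sum_{Q\in\mathcal S}|Q|\le CN^{-P}\tag{5.2}$$
for every finite nonempty family $\mathcal S$ of stopping cubes that meet $\mathcal G$.

As in the corona constructions of David and Semmes, define the positive $1$-Lipschitz function
$$\rho(y)=\min\Big\{\tfrac18,\ \min_{Q\in\mathcal S}\big(r_Q+|y-x_Q|\big)\Big\}.$$
Let $y\in\overline B_{1/2}$. The ball $B^y=B_{\rho(y)}(y)$ lies in $B_{Q'}$ for some ancestor $Q'\subset R$ of a cube of $\mathcal S$, with $r_{Q'}\le8\rho(y)$. Indeed, if $\rho(y)=1/8$, take $Q'=R$. Otherwise take the ancestor of a minimizing cube with $4\rho(y)\le r_{Q'}<8\rho(y)$. Since $Q'$ meets $\mathcal G$, (5.1) and (4.2) give
$$e(B^y)\le CN\rho(y),\qquad|b(B^y)-b_0|\le CN,\qquad d(B^y)\le C\delta S^\gamma\rho(y).$$
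In particular, $|b(B^y)|\ge S/2$.

*Step 3: quadratic approximation.* For small $\delta$, Proposition 4.1 applies in $B^y$ with $a=CN\rho(y)$. Let $\pi_y$ be the second-order Taylor polynomial at $y$ of the resulting function $h$. By (4.5) and the equation for $h$,
$$|D^2\pi_y|\le CN,\qquad F(D^2\pi_y,y)=0.\tag{5.3}$$
Choosing $\kappa\le1/5$ and then $\eta$ small in terms of $N$, we also have
$$\langle|u-\pi_y|\rangle_{\kappa B^y}\le CN(\kappa^\alpha+\eta\kappa^{-n-2})(\kappa\rho(y))^2\le(\kappa\rho(y))^2.\tag{5.4}$$

*Step 4: gluing.* By Vitali's lemma, cover $\overline B_{1/2}$ by finitely many balls $U_j=B_{t_j}(y_j)$, with $y_j\in\overline B_{1/2}$ and $t_j=\kappa\rho(y_j)/20$, such that the balls $\frac15U_j$ are disjoint. The function $\kappa\rho/20$ is $\frac1{100}$-Lipschitz. So if $2U_i$ meets $2U_j$, then $t_i$ and $t_j$ are comparable and $2U_j\subset20U_i$. In particular, the balls $2U_j$ have bounded overlap.

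Take a smooth partition of unity $\phi_j$ on $B_{1/2}$, subordinate to the balls $2U_j$, with $|D^k\phi_j|\le Ct_j^{-k}$ for $k\le2$. Put
$$w=\sum_j\phi_j\pi_{y_j}.$$
If $2U_i$ meets $2U_j$, then (5.4) and the equivalence of norms on quadratic polynomials give $|D^k(\pi_{y_i}-\pi_{y_j})|\le Ct_j^{2-k}$ on $2U_j$ for $k\le2$. Therefore
$$\int_{U_j\cap B_{1/2}}|u-w|\le Ct_j^2|U_j|,\qquad|D^2w-D^2\pi_{y_j}|\le C\ \text{ in }U_j\cap B_{1/2}.\tag{5.5}$$
By (5.3), $|F(D^2w,x)|\le C+CN\beta(x,y_j)$ in $U_j\cap B_{1/2}$. Since $\beta$ is bounded and $P>n$,
$$\int_{B_{1/2}}|F(D^2w,x)|^P\,dx\le C+CN^P\omega_F^n\le C$$
for small $\delta$. Also $\|w-\ell_{B_1}\|_{L^1(B_{1/2})}\le C$, by (5.5) and $e(R)\le1$. Caffarelli's estimate (1.4) now gives
$$\|D^2w\|_{L^P(B_{1/4})}\le C,\tag{5.6}$$
with $C$ independent of $N$.

*Step 5: $w$ detects the stopping cubes.* Let $Q\in\mathcal S$. On $B_Q$ we have $\rho\le2r_Q$, so each $U_j$ that meets $B_Q$ has $t_j\le r_Q$. By (5.5) and bounded overlap, $\langle|u-w|\rangle_{B_Q}\le Cr_Q^2$. By (4.1) and Poincaré's inequality,
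$$N<\frac{e(Q)}{r_Q}\le C+C\langle|D^2w|\rangle_{B_Q}.$$
For large $N$, it follows that $M(|D^2w|1_{B_{1/4}})\ge cN$ on $Q$. The maximal theorem and (5.6) give (5.2). ∎

**Conclusion of the proof.** We use a good-$\lambda$ argument as in [CP]. Fix $P>\max(p,n)$. For $t>\Theta(Q_0)$, the maximal cubes with $\Theta(Q)>t$ satisfy $\Theta(Q)\le C_1t$, by (4.2). Apply Lemma 5.2 to each of them. With $A=2^\gamma NC_1$, this gives
$$|\{\Theta^*>At\}|\le C_0N^{-P}|\{\Theta^*>t\}|+|\{\Gamma^*+M_qf>\delta t\}|,$$
all sets being taken in $Q_0$. Fix $N$ so large that $C_0N^{-P}A^p\le1/2$. This also fixes $\delta$ and $\omega_0$. Multiply by $t^{p-1}$, integrate up to a finite level, absorb the first term on the right, and let the level tend to infinity. We obtain
$$\|\Theta^*\|_{L^p(Q_0)}\le C\big(\Theta(Q_0)+\|\Gamma^*+M_qf\|_{L^p(Q_0)}\big)\le C\big(\|u\|_{L^1(B_1)}^m+\|f\|_{L^p(B_1)}\big).\tag{5.7}$$
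The last inequality uses Lemma 5.1 and $p>q$.

At a Lebesgue point $x$ of $Du$, we have $b(Q)\to Du(x)$ as $Q$ shrinks to $x$. Telescoping with (4.2) gives
$$|V(Du(x))-V(b(Q))|\le Cr_Q\Theta^*(x)\qquad\text{for every }Q\ni x.$$
With $Q=Q_0$, this bounds $V(Du)$ in $L^p(Q_0)$. Given two Lebesgue points $x\neq y$, choose cubes $Q\ni x$ and $Q'\ni y$ of equal diameter in $[|x-y|,2|x-y|)$. Both $B_Q$ and $B_{Q'}$ contain $B_{|x-y|}(x)$, so (4.2) gives
$$|V(Du(x))-V(Du(y))|\le C|x-y|\big(\Theta^*(x)+\Theta^*(y)\big).$$
By Hajłasz's characterization of Sobolev spaces [H], $V(Du)\in W^{1,p}(Q_0)$ and $\|D(V(Du))\|_{L^p}\le C\|\Theta^*\|_{L^p}$. Together with (5.7), this proves Theorem 1. ∎

## 6. Proof of Theorem 4

In this section $\operatorname{div}V(Du)=f$. We keep the notation of Sections 4 and 5, but with $q=1$. The comparison functions $h$ now solve $\operatorname{div}V(Dh)=0$. We check the four places where the equation was used.

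**Estimates for $h$.** Suppose that $\langle|h-\ell|\rangle_{B_1}\le1$, where $\ell$ is affine with slope $b$. Local boundedness and (1.3) give $\|h-\ell\|_{C^{1,\alpha}(B_{7/8})}\le C(1+|b|)$. By interpolation with the $L^1$ bound, $|Dh-b|\le|b|/2$ in $B_{7/8}$ once $|b|$ is large. In that case $h-\ell$ solves a uniformly elliptic linear equation whose coefficients $I+\gamma\,Dh\otimes Dh/|Dh|^2$ are bounded in $C^\alpha$. Schauder theory then gives $\|h-\ell\|_{C^{2,\alpha}(B_{1/2})}\le C$.

Thus (4.4) always holds, and (4.5) holds when $|b(B)|\ge K_0a$, for a fixed constant $K_0$.

**Proposition 4.1.** We use the truncation argument of Boccardo and Gallouët. Normalize $B=B_1$ and $a=1$, so that $\|f\|_{L^1}\le C\delta(1+|b|)^\gamma$ with $\delta\le1$. Let $h$ have the boundary values of $u$, and put $w=u-h$. Write $[\,\cdot\,]_k$ for truncation at $\pm k$. For any constant $c$, testing with $[w-c]_k-[-c]_k$ gives
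$$\int_{\{|w-c|<k\}}(|Dw|+|Dh|)^\gamma|Dw|^2\le Ck\|f\|_{L^1}.\tag{6.1}$$
With $c=0$, Poincaré's inequality yields $|\{|w|>k\}|\le Ck^{-m}\|f\|_{L^1}$. Hence
$$\|w\|_{L^1}\le C\delta^{1/m}(1+|b|)^{\gamma/m}.$$
This proves the proposition when $|b|$ is below any fixed constant.

If $|b|$ is large, then $\langle|h-\ell_B|\rangle_B\le C|b|^{\gamma/m}\ll|b|$, so $|Dh|\ge|b|/2$ in $B_{1/2}$. Let $c$ be a median of $w$ in $B_{1/2}$. By (6.1), $\int_{B_{1/2}}|D[w-c]_k|^2\le Ck\delta$. The Sobolev–Poincaré inequality with an exponent $2\chi>2$ gives
$$|B_{1/2}\cap\{|w-c|>k\}|\le C(\delta/k)^\chi.$$
Thus $\|u-(h+c)\|_{L^1(B_{1/2})}\le C\delta$. This proves Proposition 4.1, and Lemma 4.2 follows as before.

**Lemma 5.2.** In Step 3 we have $a\le CN$ and $|b(B^y)|\ge K/2$, so (4.5) applies. Replace $F$ by the constant-coefficient operator
$$F_0(X)=\operatorname{tr}X+\gamma\,\frac{b_0\cdot Xb_0}{|b_0|^2}.$$
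Since $|Dh(y)-b_0|\le CN$, we get $|F_0(D^2\pi_y)|\le CN^2/K\le1$ for large $K$. The rest of the proof is unchanged.

**Lemma 5.1.** In its place we prove
$$\|\Gamma^*\|_{L^p(Q_0)}\le C(\Gamma(Q_0)+\|f\|_{L^p}).\tag{6.2}$$
By hypothesis, we can choose $P>\max(p,2)$ with
$$\sigma:=\gamma\alpha-(P-2)(1-m\alpha)>0.$$
By the good-$\lambda$ argument above and homogeneity, it suffices to find $\delta>0$ and $C$ with the following property. If $\Gamma(Q_1)\le1$ and $\mathcal G=Q_1\cap\{M_1f\le\delta\}$, then
$$|\mathcal G\cap\{\Gamma_{Q_1}^*>N\}|\le CN^{-P}|Q_1|\qquad\text{for all large }N.\tag{6.3}$$

We choose $\tau,\kappa,\eta,\delta$ small, in this order, with $\tau$ a power of $1/2$. The *children* of a cube are its subcubes of relative size $\tau$. Let $\mathcal T$ be the family of those cubes, among $Q_1$ and its descendants in this sense, that meet $\mathcal G$. For $Q\in\mathcal T$, apply Proposition 4.1 in $B_Q$ with $a^m=r_Q\max(\Gamma(Q),1)$.

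For the children $Q'$ of $Q$, (4.4) gives $e_h(Q')\le C\tau^\alpha a$. We also have
$$\sum_{Q'}|Q'|\,e_h(Q')^{m+1}\le C\tau^2a^{m+1}|Q|.$$
If $|b(Q)|\ge K_0a$, this follows from (4.5). Otherwise, put $U=|Dh|^{\gamma/2}Dh$. The classical $W^{1,2}$ estimate for $U$ [L, Theorem 4.1] gives $r_Q^2\langle|DU|^2\rangle_{\frac14B_Q}\le Ca^{m+1}$. Since $|Dh(x)-Dh(y)|^{m+1}\le C|U(x)-U(y)|^2$, Poincaré's inequality gives $e_h(Q')^{m+1}\le Cr_{Q'}^2\langle|DU|^2\rangle_{B_{Q'}}$. Now sum over $Q'$.

Note that $2+\alpha(mP-m-1)=P+\sigma$. So these two bounds and (4.3) give, for small $\tau$ and $\eta$,
$$\sum_{Q'}|Q'|\,\Gamma(Q')^P\le(C\tau^\sigma+C_\tau\eta)\,|Q|\,(a^m/r_Q)^P\le\tfrac12|Q|\max(\Gamma(Q),1)^P.$$
Call $Q\in\mathcal T$ a *seed* if $\Gamma(Q)\le1$ but some child $Q'$ has $\Gamma(Q')>1$. Summing over finitely many generations, absorbing, and passing to the limit, we get
$$\sum_{Q\in\mathcal T,\ \Gamma(Q)>1}|Q|\,\Gamma(Q)^P\le\sum_{Q\text{ seed}}|Q|.$$
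By (4.2) and Chebyshev's inequality, (6.3) follows once the last sum is at most $C|Q_1|$.

Let $Q$ be a seed, so that $a^m=r_Q$. Then $|b(Q)|\le K_0a$, since otherwise (4.5) and (4.3) would give $e(Q')\le C\tau a\le\tau^{1/m}a$ for every child. For a child with $\Gamma(Q')>1$ we have $e_h(Q')\ge\frac12\tau^{1/m}a$. So there is $z_Q\in B_{Q'}$ with $|Dh(z_Q)|\ge c\tau^{1/m}a$.

We claim that no seed $R$ satisfies both $r_R\le\kappa r_Q$ and $|x_R-z_Q|\le\kappa r_Q$. Suppose that one does, and let $B'=B_{\kappa r_Q}(x_R)$. By (4.3) and (4.4),
$$e(B')+|b(B')-Dh(z_Q)|\le C\kappa^\alpha a,\qquad E(B')\le C\kappa^\alpha a^m.$$
Since $R$ meets $\mathcal G$, we have $d(x_R,t)\le\delta t$ for $r_R\le t\le\kappa r_Q$. Since $R$ is a seed, $|b(R)|^m\le K_0^mr_R\le K_0^m\kappa a^m$. Now (4.7) gives $|b(B')|^m\le C\kappa^\alpha a^m$. For small $\kappa$, this contradicts the lower bound on $|Dh(z_Q)|$.

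By the claim, two of the balls $B_{\kappa r_Q/2}(z_Q)\subset B_Q$ can meet only if the ratio of their radii lies in $[\kappa/2,2/\kappa]$. These balls therefore have bounded overlap, and they lie in $B_{Q_1}$. Hence $\sum_{\text{seeds}}|Q|\le C|Q_1|$, which proves (6.2).

The conclusion of Section 5 now gives (1.2). If (1.3) holds for all $\alpha<1/m$, then every $p\in(1,\infty)$ is admissible. Conversely, (1.2) with $f=0$ and $p>n$ bounds $V(Dh)$ in $C^{1-n/p}$. This gives (1.3) with $\alpha=(1-n/p)/m$, and we let $p\to\infty$. ∎

## References

[ART] D. Araújo, G. Ricarte, E. Teixeira, Geometric gradient estimates for solutions to degenerate elliptic equations, *Calc. Var. PDE* 53 (2015).

[ATU] D. Araújo, E. Teixeira, J. M. Urbano, A proof of the $C^{p'}$-regularity conjecture in the plane, *Adv. Math.* 316 (2017).

[BDW] A. Balci, L. Diening, M. Weimar, Higher order Calderón–Zygmund estimates for the $p$-Laplace equation, *J. Differential Equations* 268 (2020).

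[BKO] S.-S. Byun, H. Kim, J. Oh, Interior $W^{2,\delta}$ type estimates for degenerate fully nonlinear elliptic equations with $L^n$ data, arXiv:2411.02846.

[C] L. Caffarelli, Interior a priori estimates for solutions of fully nonlinear equations, *Ann. of Math.* 130 (1989).

[CC] L. Caffarelli, X. Cabré, *Fully Nonlinear Elliptic Equations*, AMS, 1995.

[CNS] L. Caffarelli, L. Nirenberg, J. Spruck, The Dirichlet problem for nonlinear second-order elliptic equations I, *Comm. Pure Appl. Math.* 37 (1984).

[CP] L. Caffarelli, I. Peral, On $W^{1,p}$ estimates for elliptic equations in divergence form, *Comm. Pure Appl. Math.* 51 (1998).

[CM] A. Cianchi, V. Maz'ya, Second-order two-sided estimates in nonlinear elliptic problems, *Arch. Ration. Mech. Anal.* 229 (2018).

[DKM] P. Daskalopoulos, T. Kuusi, G. Mingione, Borderline estimates for fully nonlinear elliptic equations, *Comm. PDE* 39 (2014).

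[DFKM] C. De Filippis, T. Kuusi, G. Mingione, Nonlinear Calderón–Zygmund theorems, arXiv:2612.00590.

[E] L. Escauriaza, $W^{2,n}$ a priori estimates for solutions to fully non-linear equations, *Indiana Univ. Math. J.* 42 (1993).

[FS] E. Fabes, D. Stroock, The $L^p$-integrability of Green's functions and fundamental solutions for elliptic and parabolic equations, *Duke Math. J.* 51 (1984).

[G] M. Giaquinta, *Multiple Integrals in the Calculus of Variations and Nonlinear Elliptic Systems*, Princeton, 1983.

[H] P. Hajłasz, Sobolev spaces on an arbitrary metric space, *Potential Anal.* 5 (1996).

[I] C. Imbert, Alexandroff–Bakelman–Pucci estimate and Harnack inequality for degenerate/singular fully non-linear elliptic equations, *J. Differential Equations* 250 (2011).

[IS1] C. Imbert, L. Silvestre, $C^{1,\alpha}$ regularity of solutions of some degenerate fully non-linear elliptic equations, *Adv. Math.* 233 (2013).

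[IS2] C. Imbert, L. Silvestre, Estimates on elliptic equations that hold only where the gradient is large, *J. Eur. Math. Soc.* 18 (2016).

[KL] H. Kim, S.-C. Lee, A priori estimates for solutions of degenerate fully nonlinear elliptic equations with $L^p$ data, arXiv:2605.20650.

[KM] T. Kuusi, G. Mingione, Linear potentials in nonlinear potential theory, *Arch. Ration. Mech. Anal.* 207 (2013).

[LL] S.-C. Lee, T. Lee, The $C^{p'}$-regularity conjecture near $p=2$, arXiv:2609.09966.

[L] P. Lindqvist, *Notes on the Stationary $p$-Laplace Equation*, Springer, 2019.

[MWZ] D. Ma, P. Wang, H. Zhu, The $C^{p'}$-regularity conjecture at large exponents, arXiv:2612.05326.

[Mo] C. Mooney, Harnack inequality for degenerate and singular elliptic equations with unbounded drift, *J. Differential Equations* 258 (2015).

[WYZ] J. Wang, Y. Yin, Z. Zhuang, Sharp gradient estimates and pointwise Schauder-type estimates for degenerate or singular fully nonlinear elliptic equations with $L^q$ data, arXiv:2612.11097.
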